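\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{problem*}{Problem}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\sa}{\mathrm{sa}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\RR}{RR}
\DeclareMathOperator{\sr}{sr}

\title[Finite real rank and uniform property $\Gamma$]{Finite real rank, generic tracial injectivity and uniform property $\Gamma$}
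\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every separable, unital, nuclear $C^\ast$-algebra of finite real rank, with a trace and without finite-dimensional representations, has uniform property $\Gamma$. This covers all finite values of the stable rank and of the radius of comparison. We also show that the crossed product of any free action of a countably infinite amenable group on a compact metric space has uniform property $\Gamma$, assuming neither minimality nor the uniform Rokhlin property. Both results come from a perturbation theorem that needs no amenability. It implies that, in the absence of finite-dimensional representations, a tracial ultrapower either has infinite real rank, or has real rank zero and stable rank one.
\end{abstract}

\maketitle

Property $\Gamma$ goes back to Murray and von Neumann \cite{MvN}, and by Connes' theorem \cite{Connes} it holds for every injective II$_1$ factor with separable predual. A simple, non-elementary, nuclear $C^\ast$-algebra therefore has many approximately central projections in each of its tracial representations. \emph{Uniform property $\mathit{\Gamma}$} (Definition \ref{def:gamma}) asks for one choice of such projections that works for all traces at once. It was isolated in \cite{CETWW} in order to compute the nuclear dimension of simple $\cZ$-stable $C^\ast$-algebras, and it is the usual means of transferring von Neumann algebraic arguments to $C^\ast$-algebras with large trace spaces \cite{CETW, CCEGSTW}.

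For some years it was an open question whether this uniformity is automatic for simple nuclear $C^\ast$-algebras \cite[Problem XIX]{STW}. Toms has shown that it is not, by constructing a simple AH-algebra of quadratic dimension growth without uniform property $\Gamma$ \cite{Toms:gamma}. On the other hand, Kessinger and Toms proved that subquadratic growth of a recursive subhomogeneous decomposition does give uniform property $\Gamma$ \cite{KT}. In these examples the obstruction is thus a form of high dimensionality. A general $C^\ast$-algebra comes with no such decomposition, but it does have intrinsic dimensions: the stable rank \cite{Rieffel}, the real rank \cite{BP} and the radius of comparison \cite{Toms:flat}.

\begin{problem*}
Let $A$ be a separable, simple, unital, non-elementary, nuclear $C^\ast$-algebra with a trace. If one of these three invariants is finite, does $A$ have uniform property $\Gamma$?
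\end{problem*}

The general results known to us concern the smallest value of each invariant. Vaccaro obtained uniform property $\Gamma$ from stable rank one together with tracially locally finite nuclear dimension \cite[Theorem 2]{Vaccaro}. That proof starts from Fu's theorem that the tracial ultrapower $A^\cU$ of a simple $C^\ast$-algebra of stable rank one has real rank zero \cite{Fu}, and it ends with Winter's central divisibility argument \cite{Winter:pure}. A later preprint of OpenAI \cite{OpenAI} shows that, for $A$ as in the problem, real rank zero of $A^\cU$ is enough. This settles the case of real rank zero and, with \cite{Fu}, that of stable rank one. The case of strict comparison is part of the solution of the Toms--Winter conjecture, given in \cite{OpenAI} and also in \cite{Thiel, EHSSTW}.

For crossed products by free actions of amenable groups, the known results rely on Rokhlin towers. Kerr and Szab\'o assume the small boundary property \cite{KS}, and Vaccaro assumes minimality and the uniform Rokhlin property \cite[Corollary 4.6]{Vaccaro}. Whether all free minimal actions have the uniform Rokhlin property is recorded as an open question in \cite{Vaccaro}.

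We answer the problem affirmatively, without using simplicity, and we remove all dynamical assumptions other than freeness. Representations are understood to be non-zero.

\begin{theoremintro}[Corollary \ref{cor:nuclear}, Corollary \ref{cor:cp}] \label{main:examples}
The following $C^\ast$-algebras have uniform property $\Gamma$.
\begin{enumerate}
\item Separable, unital, nuclear $C^\ast$-algebras with a trace and without finite-dimensional representations that have finite real rank, finite stable rank, or finite radius of comparison.
\item Crossed products $C(X) \rtimes G$ of free actions of countably infinite amenable groups on non-empty compact metric spaces.
\end{enumerate}
\end{theoremintro}

Nuclearity is used only through the hyperfiniteness of the tracial von Neumann algebras of $A$. We call this condition \emph{tracial hyperfiniteness} (Definition \ref{def:hyperfinite}). It also follows from tracially locally finite nuclear dimension, so the next theorem contains \cite[Theorem 2]{Vaccaro}.

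\begin{theoremintro}[Corollary \ref{cor:rr}] \label{main:rr}
Let $A$ be a separable, unital $C^\ast$-algebra with $T(A) \neq \emptyset$, without finite-dimensional representations, and of finite real rank. Then $A^\cU$ has real rank zero and stable rank one. If $A$ is also tracially hyperfinite, then it has uniform property $\Gamma$.
\end{theoremintro}

Finite real rank becomes a necessary and sufficient condition when it is imposed on $A^\cU$. Call $x \in A$ \emph{tracially injective} if $\pi_\tau(x)$ has zero kernel for every $\tau \in T(A)$.

\begin{theoremintro} \label{main:equiv}
Let $A$ be a separable, unital $C^\ast$-algebra with $T(A) \neq \emptyset$ and without finite-dimensional representations. The following are equivalent.
\begin{enumerate}
\item \label{eq1} $A^\cU$ has finite real rank.
\item \label{eq2} There is a unitary $u \in A^\cU$ such that $\tau(ua) = 0$ for all $a \in A$ and all limit traces $\tau$.
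\item \label{eq3} The tracially injective elements are norm-dense in $A$, and the self-adjoint ones are norm-dense in $A_\sa$.
\item \label{eq4} $A^\cU$ has real rank zero and stable rank one.
\end{enumerate}
If $A$ is tracially hyperfinite, for instance nuclear, then these conditions hold if and only if $A$ has uniform property $\Gamma$.
\end{theoremintro}

Condition \eqref{eq2} involves no commutation relation, which makes it easy to check. In the crossed product of a free action it is witnessed by any sequence of distinct group elements, and this is how the second part of Theorem \ref{main:examples} is proved.

The main new step is that each of \eqref{eq1} and \eqref{eq2} implies \eqref{eq3}. It is suggested by the fact that the self-adjoint matrices with a $k$-dimensional kernel form a set of codimension $k^2$. This count is used in \cite[Lemma 3.4]{Vaccaro}, following Elliott and Niu \cite[Example 3.5]{EN}, and the same quadratic behaviour is behind \cite{Toms:gamma, KT}. We have no base space on which to argue by general position, so we use the count algebraically, in the spirit of Rieffel's computation of the stable rank of matrix algebras \cite{Rieffel}. Near a given trace, the block that maps the kernel of $x$ to its cokernel can be cut into pieces and reassembled as an $n$-tuple of long thin columns, for any $n$. If $n$ exceeds the real rank, a small perturbation makes this tuple non-degenerate, and this lowers the trace of the kernel of $x$ by a definite amount. The conditions obtained near different traces are open and dense, so they can be satisfied simultaneously. No partition of unity over $T(A)$ is needed.

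For nuclear $C^\ast$-algebras, the passage from real rank zero of $A^\cU$ to uniform property $\Gamma$ is due to \cite{OpenAI}; for the reverse direction see \cite{CCEGSTW, ET}. We give a full proof for tracially hyperfinite $C^\ast$-algebras. It is assembled from the methods of \cite{OpenAI}, as explained at the start of \S\ref{S:gamma}.

\subsection*{Summary of the paper}
Notation and standard facts are collected in \S\ref{S:prelim}. In \S\ref{S:perturbation} we introduce a perturbation property for ranks and derive it from finite real rank and from condition \eqref{eq2}. In \S\ref{S:generic} we show that this property makes tracial injectivity generic, and we compute the real and stable rank of $A^\cU$. Approximately central projections are constructed in \S\ref{S:gamma}. The three theorems above are deduced in \S\ref{S:applications}.

\section{Preliminaries} \label{S:prelim}
Throughout, $A$ is a unital $C^\ast$-algebra whose space $T(A)$ of tracial states, or \emph{traces}, is non-empty. We write $A_\sa$, $A_+$, $A_1$ and $A_{1,+}$ for the self-adjoint elements, the positive elements, the contractions and the positive contractions. A \emph{symmetry} is a self-adjoint unitary. Set $\|a\|_{2,\tau} \coloneqq \tau(a^\ast a)^{1/2}$ and $\|a\|_{2,T(A)} \coloneqq \sup_{\tau \in T(A)} \|a\|_{2,\tau}$.

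For $n \ge 1$, the real rank satisfies $\RR(A) < n$ if the tuples $(b_i)_{i<n}$ with $\sum_{i<n} b_i^2$ invertible are dense in $(A_\sa)^n$. The stable rank satisfies $\sr(A) \le n$ if the tuples with $\sum_{i<n} b_i^\ast b_i$ invertible are dense in $A^n$. By \cite[Proposition 1.2]{BP},
\begin{equation} \label{eq:rr_sr}
\RR(A) \le 2\sr(A) - 1.
\end{equation}
In a $C^\ast$-algebra of real rank zero, the self-adjoint elements of finite spectrum are dense among the self-adjoint elements, and every hereditary subalgebra has real rank zero and an approximate unit of projections \cite[\S 2]{BP}.

\subsection{Tracial representations and ranks}
For $\tau \in T(A)$ let $\cN_\tau \coloneqq \pi_\tau(A)''$. We denote its faithful normal trace by $\tau$ and its centre-valued trace by $E_\tau$, and we omit $\pi_\tau$ when computing in $\cN_\tau$. Supports and spectral projections $\chi_K(h)$ are taken there. If $A$ has no finite-dimensional representations, then $\cN_\tau$ is of type II$_1$, since a summand of type I$_m$ would give an $m$-dimensional representation of $A$. On bounded sets, multiplication and continuous functional calculus are $\|\cdot\|_{2,\tau}$-continuous.

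The \emph{rank} of $x \in A$ at $\tau$ is
\begin{equation} \label{eq:rank}
r_\tau(x) \coloneqq \tau(\supp |x|) = \sup_{m \ge 1} \tau(f_m(|x|)), \quad \text{where } f_m(t) \coloneqq \min(1, mt).
\end{equation}
We use the following standard facts freely.
\begin{enumerate}[label=(R\arabic*)]
\item \label{R1} $r_\tau(x^\ast) = r_\tau(x)$, $r_\tau(x+y) \le r_\tau(x) + r_\tau(y)$, $r_\tau(xy) \le \min(r_\tau(x), r_\tau(y))$, and $|\tau(x)| \le \|x\| r_\tau(x)$.
\item \label{R2} The map $(x,\tau) \mapsto r_\tau(x)$ is lower semicontinuous on $A \times T(A)$. For $h \in A_\sa$ and closed $K \subseteq \bbR$, the map $\tau \mapsto \tau(\chi_K(h))$ is upper semicontinuous.
\item \label{R3} If $x \in \overline{Aa}$ and $y \in \overline{bA}$, then $r_\tau(xwy) \le r_\tau(awb)$ for all $w \in A$.
\end{enumerate}
The last one follows from the first two. Define
\begin{equation}
\kappa(x) \coloneqq \max_{\tau \in T(A)} \big(1 - r_\tau(x)\big).
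\end{equation}
By \ref{R2} and compactness of $T(A)$, the maximum is attained and $\kappa$ is upper semicontinuous. An element $x$ is tracially injective exactly when $\kappa(x) = 0$.

We will lift matrix units from $\cN_\sigma$ to $A$ in the following form.

\begin{lemma} \label{lemma:lift}
Let $\sigma \in T(A)$, $b \in A_+$ and $p \coloneqq \supp b \in \cN_\sigma$. Let $(e^\alpha_{ij})$ be a system of matrix units for a finite-dimensional $C^\ast$-subalgebra $D \subseteq p\cN_\sigma p$. For every $\delta > 0$ there are contractions $d_{\alpha,i}$ and positive contractions $g_\alpha$ in $\overline{bAb}$ such that $\|d_{\alpha,i} - e^\alpha_{i0}\|_{2,\sigma} < \delta$, $\|g_\alpha - e^\alpha_{00}\|_{2,\sigma} < \delta$, and
\begin{equation} \label{eq:lift}
d_{\alpha,i}^\ast d_{\beta,j}\, g_\beta = \begin{cases} g_\beta & \text{if } (\alpha,i) = (\beta,j), \\ 0 & \text{otherwise.} \end{cases}
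\end{equation}
\end{lemma}
\begin{proof}
The bounded $\|\cdot\|_{2,\sigma}$-Cauchy sequences in $\overline{bAb}$ form a $C^\ast$-algebra, which maps onto $p\cN_\sigma p$ by Kaplansky's density theorem. Completely positive contractive order zero maps with finite-dimensional domain lift along quotient maps \cite[Proposition 1.2.4]{Winter:cd}. So there are such maps $\phi \colon D \to \overline{bAb}$ with all the numbers $\|\phi(e^\alpha_{ij}) - e^\alpha_{ij}\|_{2,\sigma}$ as small as we wish.

Set $h_\alpha \coloneqq \phi(e^\alpha_{00})^2$. Order zero maps satisfy $\phi(x)\phi(y) = \phi(1_D)\phi(xy)$ \cite{WZ}. Hence $\phi(e^\alpha_{i0})^\ast \phi(e^\beta_{j0})$ equals $h_\beta$ if $(\alpha,i) = (\beta,j)$, and it is zero otherwise. Take
\[
d_{\alpha,i} \coloneqq \phi(e^\alpha_{i0}) \max(h_\alpha, 1/2)^{-1/2}, \qquad g_\alpha \coloneqq (2h_\alpha - 1)_+.
\]
Then $d_{\alpha,i}^\ast d_{\alpha,i} = \min(2h_\alpha,1)$ acts as a unit on $g_\alpha$, which gives \eqref{eq:lift}. The estimates follow from continuity of functional calculus.
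\end{proof}

\subsection{Tracial ultrapowers and uniform property $\Gamma$}
Let $\cU$ be a free ultrafilter on $\bbN$. The \emph{tracial ultrapower} $A^\cU$ is the quotient of $\ell^\infty(A)$ by the ideal of sequences with $\lim_{k \to \cU} \|a_k\|_{2,T(A)} = 0$. Constant sequences give a unital $\ast$-homomorphism $A \to A^\cU$. It need not be injective, but we suppress it from the notation. A \emph{limit trace} is a trace of the form $(a_k)_k \mapsto \lim_{k \to \cU} \tau_k(a_k)$ with $\tau_k \in T(A)$, and $T_\cU(A)$ denotes the closed convex hull of the limit traces. For $x = (x_k)_k \in A^\cU$ we have
\begin{equation} \label{eq:sup}
\sup_{\tau \in T_\cU(A)} |\tau(x)| = \lim_{k \to \cU} \sup_{\tau \in T(A)} |\tau(x_k)|.
\end{equation}
We say that $x \in A^\cU$ is \emph{centred over} a set $S \subseteq A^\cU$ if $\tau(xy) = 0$ for all $y \in S$ and $\tau \in T_\cU(A)$.

Kirchberg's $\e$-test \cite[Lemma A.1]{Kirchberg} will be used as follows. Consider countably many conditions on a finite tuple $\bar x$ of self-adjoint contractions in $A^\cU$, each of the form $\sup_{\tau \in T_\cU(A)} |\tau(P(\bar x))| = 0$, where $P$ is a non-commutative polynomial with coefficients in $A^\cU$. This includes equations $Q(\bar x) = 0$, by taking $P = Q^\ast Q$. If any finitely many of the conditions can be met up to an arbitrarily small error, then all of them can be met exactly.

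\begin{definition}[{\cite[Definition 2.1]{CETWW}}] \label{def:gamma}
A separable $A$ has \emph{uniform property $\mathit{\Gamma}$} if for each $n \ge 1$ there are projections $p_0, \dots, p_{n-1} \in A^\cU \cap A'$ with sum $1$ such that every $p_i - \frac1n$ is centred over $A$.
\end{definition}

\subsection{Tracial hyperfiniteness}
\begin{definition} \label{def:hyperfinite}
We call $A$ \emph{tracially hyperfinite} if for every $\tau \in T(A)$, finite $F \subset A$ and $\e > 0$ there is a finite-dimensional $C^\ast$-subalgebra $D \subseteq \cN_\tau$ such that each element of $F$ is at $\|\cdot\|_{2,\tau}$-distance less than $\e$ from $D$.
\end{definition}

If $B \subseteq A$ is separable and nuclear, then the weak closure of $\pi_\tau(B)$ is injective, hence hyperfinite \cite{Connes}. So a separable $A$ is tracially hyperfinite whenever its finite subsets can be approximated in $\|\cdot\|_{2,T(A)}$ from nuclear subalgebras. This applies to nuclear $C^\ast$-algebras, and to those with tracially locally finite nuclear dimension in the sense of \cite[Definition 1.5]{Vaccaro}.

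\section{A perturbation property for ranks} \label{S:perturbation}
Each of our hypotheses will be used only through the following condition. The value of the constant $\frac16$ is not important.

\begin{definition} \label{def:P}
Let $n \ge 1$. We say that $A$ has \emph{property $(\mathrm{P}_n)$} if for all $w_0, \dots, w_{n-1} \in A$, $g \in A_{1,+}$ and $\e > 0$ there are $z_0, \dots, z_{n-1} \in A$ of norm less than $\e$ such that
\begin{equation} \label{eq:P}
\sum_{i<n} r_\tau\big((w_i + z_i)g\big) > \frac16 \tau(g^2) - \e, \quad \tau \in T(A).
\end{equation}
\end{definition}

\begin{lemma} \label{lemma:rr_P}
If $\RR(A) < n$, then $A$ has property $(\mathrm{P}_n)$.
\end{lemma}
\begin{proof}
Given $w_i$, $g$ and $\e$, set $g_0 \coloneqq (g - \e)_+$ and $g_1 \coloneqq \min(1, g/\e)$. Then $g_1 g_0 = g_0$, $g_1 \in gA$, and $r_\tau(g_0) \ge \tau(g_0) \ge \tau(g^2) - \e$ for every trace $\tau$.

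Let $b_i \coloneqq w_i g_1 + g_1 w_i^\ast$. Choose $y_i \in A_\sa$ with $\|y_i\| < \e$ such that $h \coloneqq \sum_{i<n} (b_i + y_i)^2$ is invertible. Put $z_i \coloneqq (1 - \frac12 g_1) y_i$, so that $\|z_i\| < \e$ and
\[
(z_i g_1 + g_1 z_i^\ast) g_0 = \big(1 - \tfrac12 g_1\big) y_i g_0 + \tfrac12 g_1 y_i g_0 = y_i g_0.
\]
Thus $v_i \coloneqq (w_i + z_i) g_1$ satisfies $(v_i + v_i^\ast) g_0 = (b_i + y_i) g_0$, and
\[
g_0 = h^{-1} \sum_{i<n} (b_i + y_i)(v_i + v_i^\ast) g_0.
\]
Taking ranks gives $\tau(g^2) - \e \le 2 \sum_{i<n} r_\tau(v_i) \le 2\sum_{i<n} r_\tau((w_i + z_i)g)$, which implies \eqref{eq:P}.
\end{proof}

\begin{lemma} \label{lemma:descent}
If $A^\cU$ has property $(\mathrm{P}_n)$, then so does $A$.
\end{lemma}
\begin{proof}
Given $w_i \in A$, $g \in A_{1,+}$ and $\e > 0$, find $z_i \in A^\cU$ of norm less than $\e$ satisfying \eqref{eq:P} for all $\tau \in T(A^\cU)$. The supremum in \eqref{eq:rank} is increasing and $T(A^\cU)$ is compact, so there is $m$ such that
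\begin{equation} \label{eq:descent}
\sum_{i<n} \tau\big(f_m(|(w_i + z_i)g|)\big) > \frac16 \tau(g^2) - \e, \quad \tau \in T(A^\cU).
\end{equation}
Represent $z_i$ by a sequence $(z_{i,k})_k$ with $\sup_k \|z_{i,k}\| < \e$. Suppose that for every $k$ the tuple $(z_{i,k})_{i<n}$ fails \eqref{eq:P} at some $\tau_k \in T(A)$. Then \eqref{eq:descent} fails at the limit trace defined by $(\tau_k)_k$, a contradiction.
\end{proof}

The next lemma rests on a simple observation: an element that agrees with a fixed one outside a subspace of small trace must be correlated with a bounded function of it.

\begin{lemma} \label{lemma:unitary_P}
If some unitary $u \in A^\cU$ is centred over $A$, then $A$ has property $(\mathrm{P}_1)$.
\end{lemma}
\begin{proof}
For $x \in A$ let $\Lambda(x) \coloneqq x(1 + x^\ast x)^{-1}$, which has norm at most $\frac12$. The identity
\[
\Lambda(x) - \Lambda(y) = \Big( (x - y) + \Lambda(y)\big(y^\ast (y - x) + (y-x)^\ast x\big) \Big)(1 + x^\ast x)^{-1}
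\]
shows that
\begin{equation} \label{eq:Lambda}
r_\tau(\Lambda(x) - \Lambda(y)) \le 3\, r_\tau(x - y), \quad x,y \in A, \ \tau \in T(A).
\end{equation}

Fix $w \in A$, $g \in A_{1,+}$ and $\e > 0$, and represent $u$ by contractions $u_k$. Set $x_k \coloneqq u_k g$ and $y \coloneqq -\frac2\e wg$, so that $(w + \frac\e2 u_k) g = \frac\e2 (x_k - y)$. The element $x_k^\ast(\Lambda(x_k) - \Lambda(y))$ is a contraction, and $x_k^\ast \Lambda(x_k) \ge \frac12 x_k^\ast x_k$. By \ref{R1} and \eqref{eq:Lambda},
\begin{align*}
3\, r_\tau\big((w + \tfrac\e2 u_k) g\big) &\ge \big|\tau\big(x_k^\ast (\Lambda(x_k) - \Lambda(y))\big)\big| \\
&\ge \tfrac12 \tau(g u_k^\ast u_k g) - |\tau(u_k g \Lambda(y)^\ast)|.
\end{align*}
The element $g\Lambda(y)^\ast \in A$ does not depend on $k$. By \eqref{eq:sup}, the last line converges along $\cU$ to $\frac12 \tau(g^2)$, uniformly in $\tau \in T(A)$. So $z_0 \coloneqq \frac\e2 u_k$ satisfies \eqref{eq:P} for a suitable $k$.
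\end{proof}

\section{Generic tracial injectivity and the ranks of tracial ultrapowers} \label{S:generic}
The goal of this section is Theorem \ref{thm:generic}. Separability is not needed here.

\subsection{Two local estimates}
The first estimate is a Schur complement argument. It reduces the problem of shrinking a kernel to that of producing rank in a block. It is essential that one block serves for all elements near $x$.

\begin{lemma} \label{lemma:schur}
Let $x \in A$ and $\theta > 0$, and set $e \coloneqq (\theta - |x|)_+$ and $f \coloneqq (\theta - |x^\ast|)_+$. There is an open neighbourhood $V$ of $x$ with the following property. For every $x' \in V$ there is $w \in A$ such that
\begin{equation} \label{eq:schur}
1 - r_\tau(x' + z) \le \tau\big(\chi_{[0,2\theta]}(|x|)\big) - r_\tau\big((w + z) e\big)
\end{equation}
for all $z \in \overline{fAe}$ and $\tau \in T(A)$.
\end{lemma}
\begin{proof}
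Let $\eta \colon [0,\infty) \to [0,1]$ be continuous, equal to $1$ on $[0,\theta]$ and to $0$ on $[2\theta,\infty)$. Let $\psi(t) \coloneqq (1 - \eta(t))/t^2$, with $\psi(0) \coloneqq 0$. Set $h \coloneqq \eta(|x|)$ and $y \coloneqq \psi(|x|) x^\ast$. Since $x^\ast f = e x^\ast$, we have
\[
yx + h = 1, \qquad yf = 0, \qquad ey = 0, \qquad eh = e.
\]
Let $V$ be the set of all $x'$ such that $yx' + h$ is invertible. For $x' \in V$ put $v \coloneqq (yx' + h)^{-1}$ and $w \coloneqq x'v$.

Fix $z \in \overline{fAe}$. From $e(yx' + h) = e$ we get $ev = e$, hence $zv = z$. Moreover $yz = 0$. Therefore
\begin{equation} \label{eq:schur2}
(x' + z)v = w + z, \qquad y(w+z) + hv = 1.
\end{equation}
Fix $\tau$, let $q \in \cN_\tau$ be the kernel projection of $w+z$, and let $p \coloneqq \chi_{[0,2\theta]}(|x|)$. The first identity in \eqref{eq:schur2} gives $\tau(q) = 1 - r_\tau(x'+z)$. The second gives $q = hvq$, so $q \le p$. Finally $(w+z)e = (w+z)(p-q)e$, so $r_\tau((w+z)e) \le \tau(p) - \tau(q)$.
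\end{proof}

For the second estimate, fix $n, \ell \ge 1$ and set
\begin{equation} \label{eq:gamma}
\gamma \coloneqq \frac{1}{36 n^2 \ell^3}.
\end{equation}
Say that $a \in A_+$ is \emph{$\ell$-large at} $\sigma \in T(A)$ if there is a central projection $c \in \cN_\sigma$ such that
\begin{equation} \label{eq:large}
\sigma(1 - c) < \ell\gamma \quad \text{and} \quad E_\sigma(\supp a) \ge \frac1\ell\, c.
\end{equation}

\begin{lemma} \label{lemma:block}
Suppose that $A$ has property $(\mathrm{P}_n)$ and no finite-dimensional representations, and let $a, b \in A_+$ be $\ell$-large at $\sigma$. There is a neighbourhood $U$ of $\sigma$ in $T(A)$ with the following property. For every $w \in A$ and $\e > 0$ there is $z \in \overline{aAb}$ such that $\|z\| < \e$ and
\begin{equation}
r_\tau\big(a(w+z)b\big) > \gamma, \quad \tau \in U.
\end{equation}
\end{lemma}
\begin{proof}
We first cover most of the unit with $\ell$ copies of $a$. Let $c$ be as in \eqref{eq:large}. As $\cN_\sigma$ is of type II$_1$, the projection $c$ is a sum of $\ell$ equivalent projections, and each of them is subequivalent to $\supp a$. So there are partial isometries $v_j \in (\supp a)\cN_\sigma$ with $\sum_{j<\ell} v_j^\ast v_j = c$. Approximate them in $\|\cdot\|_{2,\sigma}$ by contractions $x_j \in \overline{aA}$, and set $h \coloneqq \sum_{j<\ell} x_j^\ast x_j$. The function $\chi_{[0,1/2]}$ is dominated by a continuous function with value $1$ at $0$ and value $0$ at $1$. Hence a good enough approximation gives $\sigma(\chi_{[0,1/2]}(h)) < \ell\gamma$. Define
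\[
c_j \coloneqq x_j \max(h,1/2)^{-1/2} \in \overline{aA}, \qquad C \coloneqq \sum_{j<\ell} c_j^\ast c_j = \min(2h,1).
\]
By \ref{R2}, all $\tau$ close to $\sigma$ satisfy
\begin{equation} \label{eq:C}
r_\tau(1 - C) \le \tau(\chi_{[0,1/2]}(h)) < \ell\gamma.
\end{equation}

Next we cut $b$ into $n\ell$ pieces. Since $\ell\gamma < \frac12$ and $b$ is $\ell$-large, $\sigma(\supp b) > \frac{1}{2\ell}$. The corner of $\cN_\sigma$ cut down by $\supp b$ contains a unital copy of $M_{n\ell}$, whose minimal projections have trace greater than $\frac{1}{2n\ell^2} = 18n\ell\gamma$. Apply Lemma \ref{lemma:lift} to this copy, indexing its rows by the pairs $(i,j)$ with $i<n$ and $j<\ell$. We obtain contractions $d_{ij} \in \overline{bAb}$ and $g \in A_{1,+}$ such that $d_{i'j'}^\ast d_{ij} g$ equals $g$ if $(i',j') = (i,j)$ and is zero otherwise, and such that all $\tau$ close to $\sigma$ satisfy
\begin{equation} \label{eq:g}
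\tau(g^2) > 18 n\ell\gamma.
\end{equation}
Let $U$ be a neighbourhood of $\sigma$ on which \eqref{eq:C} and \eqref{eq:g} hold.

The block is rearranged into an $n$-tuple by the linear maps
\[
R_i(x) \coloneqq \sum_{j<\ell} c_j^\ast\, x\, d_{ij}, \quad x \in A, \ i<n.
\]
By \ref{R3}, $r_\tau(R_i(x)) \le \ell\, r_\tau(axb)$. Given $w$ and $\e$, choose $0 < \delta < \min(n\ell\gamma, \e/(n\ell))$. Apply property $(\mathrm{P}_n)$ to the tuple $(R_i(w))_{i<n}$, the element $g$ and the tolerance $\delta$. By \eqref{eq:g}, this gives $z_i \in A$ with $\|z_i\| < \delta$ and
\begin{equation} \label{eq:lower}
\sum_{i<n} r_\tau\big((R_i(w) + z_i)g\big) > 2n\ell\gamma, \quad \tau \in U.
\end{equation}
Set
\[
z \coloneqq \sum_{i<n} \sum_{j<\ell} c_j z_i d_{ij}^\ast \in \overline{aAb}.
\]
Then $\|z\| \le n\ell\delta < \e$ and $R_i(z) g = C z_i g$. It follows that
\[
(R_i(w) + z_i) g = R_i(w+z) g + (1 - C) z_i g, \quad i<n.
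\]
Take ranks and sum over $i$. By \eqref{eq:lower} and \eqref{eq:C},
\[
2n\ell\gamma < n\ell\, r_\tau\big(a(w+z)b\big) + n\ell\gamma, \quad \tau \in U,
\]
which is the required inequality.
\end{proof}

\subsection{From local to global}
To apply Lemma \ref{lemma:block} to the kernel of an element, we need that kernel to be spread over almost all of the centre of $\cN_\sigma$. This may fail at a general trace. It holds at the traces where the kernel is nearly as large as possible, and only those need attention.

\begin{theorem} \label{thm:generic}
Suppose that $A$ has no finite-dimensional representations and has property $(\mathrm{P}_n)$ for some $n$. Let $Y$ be either $A$ or $A_\sa$. Then the tracially injective elements of $Y$ form a dense $G_\delta$ subset of $Y$ in the norm topology.
\end{theorem}
\begin{proof}
The sets $\{x \in Y : \kappa(x) < 6/\ell\}$ are open, so by Baire's theorem it is enough to show that each of them is dense. Fix $\ell$ and let $\gamma$ be as in \eqref{eq:gamma}. We prove the following statement.
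\begin{quote}
$(\ast)$ If $x \in Y$ and $\rho \coloneqq \kappa(x) \ge 6/\ell$, then $x$ is a limit of elements $x' \in Y$ with $\kappa(x') < \rho - \gamma/2$.
\end{quote}
As $\gamma$ does not depend on $x$, density follows by applying $(\ast)$ at most $2/\gamma$ times.

Fix $x$ and $\rho$ as in $(\ast)$. For a compact set $K \subseteq T(A)$, the set
\[
G(K) \coloneqq \{ x' \in Y : 1 - r_\tau(x') < \rho - \gamma/2 \text{ for all } \tau \in K \}
\]
is open by \ref{R2}. We show that for each $\sigma \in T(A)$ there are a compact neighbourhood $K_\sigma$ of $\sigma$ and an open neighbourhood $V_\sigma$ of $x$ in $Y$ such that
\begin{equation} \label{eq:local_dense}
V_\sigma \subseteq \overline{G(K_\sigma)}.
\end{equation}
This implies $(\ast)$. Indeed, finitely many sets $K_{\sigma_j}$ cover $T(A)$. A finite intersection of dense open sets is dense, so the closure of $G(T(A)) = \bigcap_j G(K_{\sigma_j})$ contains $\bigcap_j V_{\sigma_j}$, and in particular it contains $x$.

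Fix $\sigma$, and let $q \in \cN_\sigma$ be the kernel projection of $x$. If $\sigma(q) < \rho - \gamma/2$, then \eqref{eq:local_dense} can be arranged by \ref{R2}. Assume from now on that $\sigma(q) \ge \rho - \gamma/2$.

For each non-zero central projection $c \in \cN_\sigma$, the normal trace $\sigma(c\,\cdot)/\sigma(c)$ restricts to a trace on $A$, at which $x$ has rank $1 - \sigma(cq)/\sigma(c)$. Hence $\sigma(cq) \le \rho\, \sigma(c)$ for all such $c$, which means that $E_\sigma(q) \le \rho$. Now let $c \coloneqq \chi_{[\rho/2,\rho]}(E_\sigma(q))$. Then
\[
\frac\rho2\, \sigma(1-c) \le \sigma\big(\rho - E_\sigma(q)\big) \le \frac\gamma2.
\]
Since $\rho \ge 6/\ell$, we obtain
\begin{equation} \label{eq:spread}
\sigma(1-c) \le \frac{\ell\gamma}{6} \quad \text{and} \quad E_\sigma(q) \ge \frac3\ell\, c.
\end{equation}

As $\sigma(q) \le \rho$, by \ref{R2} there is $\theta > 0$ such that all $\tau$ close to $\sigma$ satisfy
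\begin{equation} \label{eq:theta}
\tau\big(\chi_{[0,2\theta]}(|x|)\big) < \rho + \gamma/2.
\end{equation}
Let $e$, $f$ and $V$ be given by Lemma \ref{lemma:schur} for $x$ and $\theta$. We choose positive elements $a \in \overline{fAf}$ and $b \in \overline{eAe}$ that are $\ell$-large at $\sigma$, with $ab = 0$ in the case $Y = A_\sa$.

If $Y = A$, take $a \coloneqq f$ and $b \coloneqq e$. Their supports dominate the kernel projections of $x^\ast$ and of $x$, respectively. These two projections are equivalent because $\cN_\sigma$ is finite, so $a$ and $b$ are $\ell$-large by \eqref{eq:spread}.

If $Y = A_\sa$, then $e = f$. Write $q = q_+ + q_-$ as a sum of two equivalent projections. Since $q \le \supp e$, there are self-adjoint contractions $s_m \in \overline{eAe}$ converging to $q_+ - q_-$ in $\|\cdot\|_{2,\sigma}$. Both $E_\sigma((s_m)_+)$ and $E_\sigma((s_m)_-)$ then converge in $\|\cdot\|_{2,\sigma}$ to $\frac12 E_\sigma(q) \ge \frac{3}{2\ell} c$. By Chebyshev's inequality, the central projections $c\, \chi_{[1/\ell,1]}(E_\sigma((s_m)_\pm))$ have traces converging to $\sigma(c)$. A positive contraction is dominated by its support. So, by \eqref{eq:spread}, $a \coloneqq (s_m)_+$ and $b \coloneqq (s_m)_-$ are $\ell$-large for large $m$.

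Let $U$ be given by Lemma \ref{lemma:block} for $a$ and $b$. Let $K_\sigma \subseteq U$ be a compact neighbourhood of $\sigma$ on which \eqref{eq:theta} holds, and set $V_\sigma \coloneqq V \cap Y$. Given $x' \in V_\sigma$, let $w$ be as in Lemma \ref{lemma:schur}. There is $z \in \overline{aAb}$ of arbitrarily small norm such that $r_\tau(a(w+z)b) > \gamma$ for all $\tau \in K_\sigma$. Put $z' \coloneqq z$ if $Y = A$, and $z' \coloneqq z + z^\ast$ if $Y = A_\sa$. In the second case $az^\ast = 0$, because $ab = 0$. In both cases $z' \in Y \cap \overline{fAe}$ and, by \ref{R3},
\[
r_\tau\big((w+z')e\big) \ge r_\tau\big(a(w+z')b\big) = r_\tau\big(a(w+z)b\big) > \gamma, \quad \tau \in K_\sigma.
\]
By \eqref{eq:schur} and \eqref{eq:theta}, $x' + z' \in G(K_\sigma)$. This proves \eqref{eq:local_dense}.
\end{proof}

The self-adjoint half of the next proposition is a special case of \cite[Proposition 3.3]{EN}.

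\begin{proposition} \label{prop:ranks}
If the tracially injective elements are dense in $A$, then $A^\cU$ has stable rank one. If the self-adjoint tracially injective elements are dense in $A_\sa$, then $A^\cU$ has real rank zero.
\end{proposition}
\begin{proof}
Suppose that $x \in A^\cU$ is represented by tracially injective elements $x_k$. For $m \ge 1$, the contraction $v_{k,m} \coloneqq x_k \max(|x_k|, 1/m)^{-1}$ satisfies $|v_{k,m}| = f_m(|x_k|)$ and $\big\|x_k - v_{k,m}|x_k|\big\| \le 1/m$. By Dini's theorem there is $m_k \ge k$ such that $v_k \coloneqq v_{k,m_k}$ satisfies
\[
\tau(v_k v_k^\ast) = \tau(v_k^\ast v_k) > 1 - 1/k, \quad \tau \in T(A).
\]
Then $v \coloneqq (v_k)_k$ is a unitary in $A^\cU$ and $x = v|x|$. So $x$ is the limit of the invertible elements $v(|x| + \e)$ as $\e \to 0^+$. If the $x_k$ are self-adjoint, then $v$ is self-adjoint and commutes with $|x|$, so these invertible elements are self-adjoint too.
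\end{proof}

\section{Tracial ultrapowers with real rank zero and uniform property $\Gamma$} \label{S:gamma}
In this section $A$ is separable and has no finite-dimensional representations, and $M \coloneqq A^\cU$ is assumed to have real rank zero.

We combine two of the constructions in \cite{OpenAI}. The first uses real rank zero to compress finitely many elements to scalars and then divides the resulting projections in trace, building on \cite{Zhang} and \cite[Lemma 2.1]{Vaccaro}. The second is carried out there under strict comparison. It forms a weighted sum of centred symmetries, bounds its fourth moment by three, and passes to a Gaussian limit. Our only substantial change is Lemma \ref{lemma:convex}, which replaces the approximations supplied by nuclearity. That the absence of finite-dimensional representations can stand in for simplicity in such arguments was observed in \cite{KT}.

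\subsection{Centred symmetries}
We need two facts about a unital $C^\ast$-algebra $B$ of real rank zero.
\begin{enumerate}[label=(F\arabic*)]
\item \label{F1} If $B$ has no representation of dimension less than $m$, then there is a unital $\ast$-homomorphism $\bigoplus_{j<t} M_{m_j} \to B$ with all $m_j \ge m$ \cite{PR}.
\item \label{F2} If $q, f \in B$ are projections and $f$ is full, then $q$ is a finite sum of orthogonal projections $q_0 \precsim q_1 \precsim \dots \precsim q_{t-1} \precsim f$, where $\precsim$ is Murray--von Neumann subequivalence \cite[Lemma 1.1]{Zhang}.
\end{enumerate}

\begin{lemma} \label{lemma:symmetry}
Let $D \subseteq M$ be a finite-dimensional $C^\ast$-subalgebra containing $1_M$, and let $S \subseteq M$ be norm-separable. There is a symmetry in $M \cap D'$ that is centred over $S$.
\end{lemma}
\begin{proof}
Let $q \in M$ be a projection and $m \ge 1$. A finite-dimensional representation of $M$ would give one of $A$, so \ref{F1} applies to $M$. Adding up the images of one minimal projection from each summand gives a full projection $f$ with $\tau(f) \le 1/m$ for all $\tau \in T(M)$. Decompose $q$ as in \ref{F2}. For each $\tau$ the numbers $\tau(q_j)$ are non-decreasing, so their alternating sum has absolute value at most $\tau(f)$. Considering $\sum_j (-1)^j q_j$, we see that $qMq$ has symmetries whose trace is arbitrarily small, uniformly on $T(M)$.

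Now let $p \in M$ be a projection, $F \subset M$ a finite set of self-adjoint contractions, and $0 < \e < 1$. There are non-zero orthogonal projections $p_j$ with sum $p$, and scalars $\lambda_{j,x}$, such that
\[
\|p_j x p_j - \lambda_{j,x} p_j\| < \e, \quad x \in F.
\]
For one element $x$, take the spectral projections of a finite-spectrum approximation to $pxp$ in $pMp$. For the next element, repeat this inside each of the resulting corners, and so on; the earlier estimates pass to subprojections. Note that $|\lambda_{j,x}| \le 2$. Choose symmetries $s_j$ of $p_jMp_j$ with $\sum_j |\tau(s_j)| < \e$ for all $\tau \in T(M)$. Their sum $s$ is a symmetry of $pMp$, and
\[
|\tau(sx)| = \Big| \sum\nolimits_j \tau(s_j p_j x p_j) \Big| \le 3\e, \quad x \in F, \ \tau \in T(M).
\]
By the $\e$-test, $pMp$ has a symmetry that is centred over any prescribed norm-separable subset of $M$.

Finally, let $(e^\alpha_{ij})$ be matrix units for $D$. Choose a symmetry $s_\alpha$ of $e^\alpha_{00} M e^\alpha_{00}$ that is centred over $\bigcup_i e^\alpha_{0i} S e^\alpha_{i0}$. Then $\sum_{\alpha,i} e^\alpha_{i0} s_\alpha e^\alpha_{0i}$ is as required.
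\end{proof}

\subsection{Approximately central elements}

\begin{lemma} \label{lemma:convex}
Suppose that $A$ is tracially hyperfinite, and let $F \subset A$ be finite and $\e > 0$. There are finite-dimensional unital $C^\ast$-subalgebras $D_0, \dots, D_{m-1} \subseteq M$, elements $a_k \in D_k$ for $a \in F$ and $k<m$, and numbers $\lambda_k \ge 0$ with sum $1$, such that
\begin{equation} \label{eq:convex}
\sum_{k<m} \lambda_k \sum_{a \in F} \|a - a_k\|_{2,\tau}^2 < \e, \quad \tau \in T_\cU(A).
\end{equation}
\end{lemma}
\begin{proof}
Fix $\sigma \in T_\cU(A)$, and write $\sigma$ also for the trace it induces on $A$. Choose a finite-dimensional subalgebra of $\cN_\sigma$, with matrix units $(e^\alpha_{ij})$, such that the squared $\|\cdot\|_{2,\sigma}$-distances from the elements of $F$ to it have sum less than $\e$. For $\delta > 0$, let $d_{\alpha,i}, g_\alpha \in A$ be given by Lemma \ref{lemma:lift} with $b = 1$. By real rank zero there are projections $p_\alpha \in \overline{g_\alpha M g_\alpha}$ with $\|g_\alpha p_\alpha - g_\alpha\| < \delta$.

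The relations \eqref{eq:lift} remain true with $p_\beta$ in place of $g_\beta$. So the elements $d_{\alpha,i} p_\alpha d_{\alpha,j}^\ast$ satisfy the matrix unit relations, and together with $1_M$ they span a finite-dimensional $C^\ast$-algebra $D_\sigma \subseteq M$. Moreover,
\[
\|p_\alpha - g_\alpha\|_{2,\sigma} \le \|(d_{\alpha,0}^\ast d_{\alpha,0} - g_\alpha) p_\alpha\|_{2,\sigma} + \|g_\alpha p_\alpha - g_\alpha\| \le 4\delta.
\]
Thus, in $\|\cdot\|_{2,\sigma}$, the element $d_{\alpha,i} g_\alpha d_{\alpha,j}^\ast \in A$ is within $4\delta$ of $d_{\alpha,i} p_\alpha d_{\alpha,j}^\ast$ in $M$, and within $3\delta$ of $e^\alpha_{ij}$ in $\cN_\sigma$. For small $\delta$ we therefore find elements $a_\sigma \in D_\sigma$, for $a \in F$, such that the continuous affine function
\[
H_\sigma(\tau) \coloneqq \sum_{a \in F} \|a - a_\sigma\|_{2,\tau}^2, \quad \tau \in T_\cU(A),
\]
satisfies $H_\sigma(\sigma) < \e$.

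By compactness there are $\sigma_0, \dots, \sigma_{m-1}$ such that $\min_{k<m} H_{\sigma_k} < \e$ on $T_\cU(A)$. The compact convex set $\{(H_{\sigma_k}(\tau))_{k<m} : \tau \in T_\cU(A)\}$ is then disjoint from $[\e,\infty)^m$. Choose a linear functional whose maximum on the first set is less than its infimum on the second. Its coefficients are non-negative, and normalising them gives the $\lambda_k$.
\end{proof}

\begin{lemma} \label{lemma:moments}
Suppose that $A$ is tracially hyperfinite. For every norm-compact $K \subset A$ and $\e > 0$ there is $x \in A_\sa$ such that, for all $a \in K$ and $\tau \in T(A)$,
\begin{equation} \label{eq:moments}
\|[x,a]\|_{2,\tau} < \e, \quad |\tau(xa)| < \e, \quad |\tau((x^2 - 1)a)| < \e, \quad \tau(x^4) < 4.
\end{equation}
\end{lemma}
\begin{proof}
The last inequality gives $\tau(x^2) < 2$, so the other three quantities are $3$-Lipschitz in $a$ for the operator norm. Passing to a finite net, and then to real and imaginary parts, we may assume that $K$ is a finite subset of $A_\sa$. By \eqref{eq:sup}, it is enough to find $x \in M_\sa$ satisfying \eqref{eq:moments} on the compact set $T_\cU(A)$.

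Apply Lemma \ref{lemma:convex} to $K$ and $\e^2/4$. By Lemma \ref{lemma:symmetry}, choose successively symmetries $s_k \in M \cap D_k'$ such that $s_k$ is centred over $C^\ast(A, s_0, \dots, s_{k-1})$. Set $x \coloneqq \sum_{k<m} \lambda_k^{1/2} s_k$, and fix $\tau \in T_\cU(A)$.

Consider a word in the $s_k$ and in elements of $A$. If its largest index $k$ occurs exactly once, then its trace is zero. For $a \in K$ it follows that $\tau(xa) = 0$, that $\tau(x^2a) = \tau(a)$, and that
\[
\|[x,a]\|_{2,\tau}^2 = \sum_{k<m} \lambda_k \|[s_k,a]\|_{2,\tau}^2 \le 4 \sum_{k<m} \lambda_k \|a - a_k\|_{2,\tau}^2 < \e^2.
\]
Let $y_k \coloneqq \sum_{j<k} \lambda_j^{1/2} s_j$ and $t_k \coloneqq \tau(y_k^2) = \sum_{j<k} \lambda_j$. Since $s_k^2 = 1$ and $s_k$ is centred over $C^\ast(y_k)$,
\begin{align*}
\tau(y_{k+1}^4) &= \tau(y_k^4) + \lambda_k\big(4\tau(y_k^2) + 2\tau(y_k s_k y_k s_k)\big) + \lambda_k^2 \\
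&\le \tau(y_k^4) + 6\lambda_k t_k + \lambda_k^2.
\end{align*}
By induction $\tau(y_k^4) \le 3t_k^2$, and so $\tau(x^4) \le 3$.
\end{proof}

\begin{theorem}[{cf.\ \cite{OpenAI}}] \label{thm:gamma}
Let $A$ be a separable, unital, tracially hyperfinite $C^\ast$-algebra with $T(A) \ne \emptyset$ and without finite-dimensional representations. If $A^\cU$ has real rank zero, then $A$ has uniform property $\Gamma$.
\end{theorem}
\begin{proof}
We use two standard estimates, valid for $y, z \in A_\sa$, $a \in A$ and $\tau \in T(A)$:
\begin{equation} \label{eq:duhamel}
\|[e^{iy},a]\|_{2,\tau} \le \|[y,a]\|_{2,\tau}, \qquad \|e^{i(y+z)} - e^{iy}e^{iz}\|_{2,\tau} \le \|[y,z]\|_{2,\tau}.
\end{equation}
They follow by differentiating $e^{isy} a e^{-isy}$ and $e^{-is(y+z)} e^{isy} e^{isz}$ in $s \in [0,1]$.

Let $(F_N)_N$ be an increasing sequence of finite sets whose union is dense in $A_1$. Fix $N \ge 1$ and set $y_0 \coloneqq 0$. For $k<N$, let $x_k$ be given by Lemma \ref{lemma:moments} for the tolerance $N^{-3}$ and the compact set
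\[
\{y_k\} \cup \{ a e^{ity_k} : a \in F_N, \ |t| \le N^{1/2} \},
\]
and set $y_{k+1} \coloneqq y_k + N^{-1/2} x_k$. Write $h_N$ for the final element $y_N$. Then
\begin{equation} \label{eq:h_central}
\|[h_N,a]\|_{2,T(A)} \le N^{-5/2}, \quad a \in F_N.
\end{equation}

Let $a \in F_N$, $|t| \le N^{1/2}$ and $\tau \in T(A)$. Put $b \coloneqq a e^{ity_k}$ and $\xi \coloneqq tN^{-1/2}$, so $|\xi| \le 1$. By \eqref{eq:duhamel},
\[
|\tau(a e^{ity_{k+1}}) - \tau(b e^{i\xi x_k})| \le N^{-5/2}.
\]
We have $|e^{is} - 1 - is + s^2/2| \le |s|^3/6$ for real $s$, and $\tau(|x_k|^3) \le 4^{3/4} < 6$. Hence \eqref{eq:moments} gives
\[
\big|\tau(b e^{i\xi x_k}) - (1 - \xi^2/2)\tau(b)\big| \le 2N^{-3} + |\xi|^3.
\]
Combining these estimates for all $k<N$, we get
\begin{equation} \label{eq:clt}
\Big| \tau(a e^{ith_N}) - \Big(1 - \frac{t^2}{2N}\Big)^N \tau(a) \Big| \le 3N^{-3/2} + |t|^3 N^{-1/2}.
\end{equation}

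Define a $\ast$-homomorphism $\Phi \colon C_0(\bbR) \to A^\cU$ by $\Phi(f) \coloneqq (f(h_N))_N$, and let $\mu$ be the standard Gaussian measure. For a Schwartz function $f$, write $f(s) = \int \hat f(t) e^{its}\,dt$. By \eqref{eq:duhamel} and \eqref{eq:h_central}, $\Phi(f)$ commutes with $A$. The bound in \eqref{eq:clt} does not depend on $\tau$, so dominated convergence gives
\begin{equation} \label{eq:gauss}
\tau(a\Phi(f)) = \tau(a) \int f\,d\mu, \quad a \in A, \ \tau \in T_\cU(A).
\end{equation}
By density, both conclusions hold for all $f \in C_0(\bbR)$.

Given $n \ge 1$ and $\e > 0$, divide $\bbR$ into $n$ intervals of measure $1/n$. Choose continuous functions $\phi_j \colon \bbR \to [0,1]$, for $j<n$, compactly supported in their interiors and with $\int \phi_j\,d\mu > 1/n - \e$. The elements $\Phi(\phi_j)$ are pairwise orthogonal positive contractions in $A^\cU \cap A'$. By \eqref{eq:gauss}, for $a \in A_1$ and $\tau \in T_\cU(A)$,
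\[
\Big\|1 - \sum\nolimits_{j<n} \Phi(\phi_j)\Big\|_{2,\tau}^2 \le n\e, \qquad \Big|\tau(a\Phi(\phi_j)) - \frac1n \tau(a)\Big| \le \e.
\]
The $\e$-test gives pairwise orthogonal self-adjoint elements $p_j \in A^\cU \cap A'$ with sum $1$ such that each $p_j - \frac1n$ is centred over $A$. They are projections, since $p_j = p_j \sum_{i<n} p_i = p_j^2$.
\end{proof}

\section{Uniform property $\Gamma$ for algebras of finite real rank and crossed products} \label{S:applications}
We now combine the results of the last three sections.

\begin{proof}[Proof of Theorem \ref{main:equiv}]
If \eqref{eq1} holds, then $A^\cU$ has property $(\mathrm{P}_n)$ for some $n$ by Lemma \ref{lemma:rr_P}, and so does $A$ by Lemma \ref{lemma:descent}. If \eqref{eq2} holds, then $A$ has property $(\mathrm{P}_1)$ by Lemma \ref{lemma:unitary_P}. In either case Theorem \ref{thm:generic} gives \eqref{eq3}. Proposition \ref{prop:ranks} shows that \eqref{eq3} implies \eqref{eq4}. Condition \eqref{eq4} trivially implies \eqref{eq1}, and it implies \eqref{eq2} by Lemma \ref{lemma:symmetry} with $D = \bbC 1$ and $S = A$.

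If $A$ has uniform property $\Gamma$, then Definition \ref{def:gamma} with $n=2$ gives the unitary $p_0 - p_1$, which witnesses \eqref{eq2}. If $A$ is tracially hyperfinite, then \eqref{eq4} implies uniform property $\Gamma$ by Theorem \ref{thm:gamma}.
\end{proof}

\subsection{Real rank, stable rank and radius of comparison}

\begin{corollary} \label{cor:rr}
Let $A$ be a separable, unital $C^\ast$-algebra with $T(A) \ne \emptyset$ and without finite-dimensional representations. If $\RR(A) < \infty$, then $A$ satisfies conditions \eqref{eq1}--\eqref{eq4} of Theorem \ref{main:equiv}. If $A$ is moreover tracially hyperfinite, then it has uniform property $\Gamma$.
\end{corollary}
\begin{proof}
Lemma \ref{lemma:rr_P} and Theorem \ref{thm:generic} give condition \eqref{eq3}, so Theorem \ref{main:equiv} applies.
\end{proof}

For $r \ge 0$, the algebra $A$ has \emph{$r$-comparison} if a positive matrix $a$ over $A$ is Cuntz subequivalent to a positive matrix $b$ whenever $d_\tau(a) + r < d_\tau(b)$ for all normalised $2$-quasitraces $\tau$. Here $d_\tau(a) \coloneqq \lim_m \tau(a^{1/m})$, and the unit of $M_n(A)$ has $d_\tau$ equal to $n$. The radius of comparison is the infimum of such $r$ \cite[Definition 6.1]{Toms:flat}. The following bound is elementary and may well be known; we include a proof for lack of a reference.

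\begin{proposition} \label{prop:rc}
If $A$ has $r$-comparison, then $\sr(A) \le n$ for every integer $n > r+2$.
\end{proposition}
\begin{proof}
Let $w \in M_{n,1}(A)$ be a column and let $\theta > 0$. Set $y \coloneqq (ww^\ast)^{1/2} \in M_n(A)$ and $h \coloneqq (\theta - y)_+$. The element $h + y$ is invertible and $d_\tau(y) = d_\tau(w^\ast w) \le 1$. Hence $d_\tau(h) \ge n - 1 > d_\tau(1_A) + r$ for all $\tau$, so $1_A$ is Cuntz subequivalent to $h$. Thus there is a column $x$ with $x^\ast h x$ invertible, and $v \coloneqq h^{1/2} x (x^\ast h x)^{-1/2}$ satisfies $v^\ast v = 1_A$.

Let $w' \coloneqq (y - \theta)_+ \max(y,\theta)^{-1} w$. Then $\|w - w'\| \le \theta$ and $v^\ast w' = 0$. So the column $w' + \theta v$ is within $2\theta$ of $w$, and $(w' + \theta v)^\ast (w' + \theta v) \ge \theta^2$ is invertible.
\end{proof}

\begin{corollary} \label{cor:nuclear}
Let $A$ be a separable, unital $C^\ast$-algebra with $T(A) \ne \emptyset$ and without finite-dimensional representations. Suppose that $A$ is nuclear, or that it has tracially locally finite nuclear dimension. If the real rank, the stable rank or the radius of comparison of $A$ is finite, then $A$ has uniform property $\Gamma$.
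\end{corollary}
\begin{proof}
By Proposition \ref{prop:rc} and \eqref{eq:rr_sr}, the real rank is finite in all three cases. As noted after Definition \ref{def:hyperfinite}, $A$ is tracially hyperfinite. Now apply Corollary \ref{cor:rr}.
\end{proof}

Simple, unital, non-elementary $C^\ast$-algebras have no finite-dimensional representations, so this solves the problem stated in the introduction. In particular, every counterexample to \cite[Problem XIX]{STW}, such as the one in \cite{Toms:gamma}, has infinite real rank, stable rank and radius of comparison. By Theorem \ref{main:equiv}, its tracial ultrapower has infinite real rank as well.

\begin{remark}
None of the three main hypotheses of Theorem \ref{main:rr} can simply be dropped from its last assertion. For finite real rank, this is shown by \cite{Toms:gamma}. For the absence of finite-dimensional representations, consider $\bbC$. For tracial hyperfiniteness, consider the reduced $C^\ast$-algebra of the free group on two generators. It is simple and has stable rank one \cite{DHR}, but the free group factor does not have property $\Gamma$ \cite{MvN}.
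\end{remark}

\subsection{Crossed products}
We write $u_g$ for the canonical unitaries of a crossed product. The next statement makes no regularity assumption on the coefficient algebra beyond nuclearity.

\begin{proposition} \label{prop:cp}
Let a countably infinite group $G$ act on a separable unital $C^\ast$-algebra $B$, and let $A \coloneqq B \rtimes_r G$. Suppose that $T(A) \ne \emptyset$ and that
\begin{equation} \label{eq:cp}
\tau(bu_g) = 0, \quad \tau \in T(A), \ b \in B, \ g \in G \setminus \{1\}.
\end{equation}
Then $A^\cU$ has real rank zero and stable rank one. If $B$ is nuclear and $G$ is amenable, then $A$ has uniform property $\Gamma$.
\end{proposition}
\begin{proof}
By \eqref{eq:cp}, the unitaries $u_g$ form an infinite orthonormal family with respect to every trace. So $A$ has no finite-dimensional representations. Let $(g_k)_k$ be a sequence of distinct elements of $G$, and set $u \coloneqq (u_{g_k})_k \in A^\cU$. For $b \in B$ and $h \in G$, the element $u_{g_k} b u_h$ lies in $B u_{g_k h}$. For all but at most one $k$, it is therefore annihilated by every trace. The elements $bu_h$ span a dense subspace of $A$, so the unitary $u$ is centred over $A$. Now apply Theorem \ref{main:equiv}, recalling that $A$ is nuclear when $B$ is nuclear and $G$ is amenable.
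\end{proof}

\begin{corollary} \label{cor:cp}
Let $G \curvearrowright X$ be a free action of a countably infinite amenable group on a non-empty compact metric space. Then $C(X) \rtimes G$ has uniform property $\Gamma$.
\end{corollary}
\begin{proof}
Amenability provides an invariant probability measure, and hence a trace. Let $\tau$ be any trace and let $g \ne 1$. If $f \in C(X)_+$ is supported in an open set $W$ with $W \cap gW = \emptyset$, then $\tau(fu_g) = \tau(f^{1/2} u_g f^{1/2}) = 0$. By freeness such sets $W$ cover $X$, so a partition of unity gives \eqref{eq:cp}. The conclusion follows from Proposition \ref{prop:cp}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP}
L.~G. Brown and G.~K. Pedersen, \emph{$C^\ast$-algebras of real rank zero}, J. Funct. Anal. \textbf{99} (1991), 131--149.

\bibitem{CCEGSTW}
J.~R. Carri\'on, J.~Castillejos, S.~Evington, J.~Gabe, C.~Schafhauser, A.~Tikuisis and S.~White, \emph{Tracially complete $C^\ast$-algebras}, preprint arXiv:2310.20594.

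\bibitem{CETW}
J.~Castillejos, S.~Evington, A.~Tikuisis and S.~White, \emph{Uniform property $\Gamma$}, Int. Math. Res. Not. IMRN (2022), no.~13, 9864--9908.

\bibitem{CETWW}
J.~Castillejos, S.~Evington, A.~Tikuisis, S.~White and W.~Winter, \emph{Nuclear dimension of simple $C^\ast$-algebras}, Invent. Math. \textbf{224} (2021), 245--290.

\bibitem{Connes}
A.~Connes, \emph{Classification of injective factors}, Ann. of Math. (2) \textbf{104} (1976), 73--115.

\bibitem{DHR}
K.~Dykema, U.~Haagerup and M.~R{\o}rdam, \emph{The stable rank of some free product $C^\ast$-algebras}, Duke Math. J. \textbf{90} (1997), 95--121.

\bibitem{EN}
G.~A. Elliott and Z.~Niu, \emph{On the small boundary property and $\cZ$-absorption}, preprint arXiv:2504.03611.

\bibitem{EHSSTW}
S.~Evington, S.~Hua, C.~Schafhauser, A.~Seth, A.~Tikuisis and S.~White, \emph{Regular simple nuclear $C^\ast$-algebras}, preprint arXiv:2610.09390.

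\bibitem{ET}
S.~Evington and A.~Tikuisis, \emph{The real and stable rank of tracially complete $C^\ast$-algebras}, preprint arXiv:2604.24206.

\bibitem{Fu}
X.~Fu, \emph{From stable rank one to real rank zero: a note on tracial approximate oscillation zero}, preprint arXiv:2512.23911.

\bibitem{KS}
D.~Kerr and G.~Szab\'o, \emph{Almost finiteness and the small boundary property}, Comm. Math. Phys. \textbf{374} (2020), 1--31.

\bibitem{KT}
E.~Kessinger and A.~S. Toms, \emph{Subquadratic growth and uniform property $\Gamma$}, preprint arXiv:2607.23817.

\bibitem{Kirchberg}
E.~Kirchberg, \emph{Central sequences in $C^\ast$-algebras and strongly purely infinite algebras}, in Operator Algebras: The Abel Symposium 2004, Springer, Berlin, 2006, 175--231.

\bibitem{MvN}
F.~J. Murray and J.~von Neumann, \emph{On rings of operators. IV}, Ann. of Math. (2) \textbf{44} (1943), 716--808.

\bibitem{OpenAI}
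OpenAI, \emph{Tracial projection methods and uniform property $\Gamma$}, preprint dated 23 September 2026, \url{https://github.com/openai/math}.

\bibitem{PR}
F.~Perera and M.~R{\o}rdam, \emph{AF-embeddings into $C^\ast$-algebras of real rank zero}, J. Funct. Anal. \textbf{217} (2004), 142--170.

\bibitem{Rieffel}
M.~A. Rieffel, \emph{Dimension and stable rank in the $K$-theory of $C^\ast$-algebras}, Proc. London Math. Soc. (3) \textbf{46} (1983), 301--333.

\bibitem{STW}
C.~Schafhauser, A.~Tikuisis and S.~White, \emph{Nuclear $C^\ast$-algebras: 99 problems}, preprint arXiv:2506.10902.

\bibitem{Thiel}
H.~Thiel, \emph{Ranks of operators and pureness of $C^\ast$-algebras}, preprint arXiv:2610.06761.

\bibitem{Toms:flat}
A.~S. Toms, \emph{Flat dimension growth for $C^\ast$-algebras}, J. Funct. Anal. \textbf{238} (2006), 678--708.

\bibitem{Toms:gamma}
A.~S. Toms, \emph{Schubert calculus and uniform property $\Gamma$}, preprint arXiv:2606.12188.

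\bibitem{Vaccaro}
A.~Vaccaro, \emph{Stable rank one, tracial local homogeneity and uniform property $\Gamma$}, preprint arXiv:2604.24682.

\bibitem{Winter:cd}
W.~Winter, \emph{Covering dimension for nuclear $C^\ast$-algebras. II}, Trans. Amer. Math. Soc. \textbf{361} (2009), 4143--4167.

\bibitem{Winter:pure}
W.~Winter, \emph{Nuclear dimension and $\cZ$-stability of pure $C^\ast$-algebras}, Invent. Math. \textbf{187} (2012), 259--342.

\bibitem{WZ}
W.~Winter and J.~Zacharias, \emph{Completely positive maps of order zero}, M\"unster J. Math. \textbf{2} (2009), 311--324.

\bibitem{Zhang}
S.~Zhang, \emph{$C^\ast$-algebras with real rank zero and the internal structure of their corona and multiplier algebras. III}, Canad. J. Math. \textbf{42} (1990), 159--190.

\end{thebibliography}

\end{document}
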